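\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{coro}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\g}{\mathfrak g}
\newcommand{\s}{\mathfrak s}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\tM}{\widetilde{\mathcal M}}
\newcommand{\Om}{\mathcal O^{\min}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}

\title[Homological finiteness for Cartan type]{Gelfand's finiteness problem and parabolic BGG categories for Lie superalgebras of Cartan type}
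\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{17B56, 17B65, 17B66, 17B10}
\keywords{Lie superalgebras of Cartan type, parabolic BGG category, Gelfand--Fuks cohomology, tensor modules, noetherian modules}

\begin{abstract}
We study the homological algebra of the Lie algebras and superalgebras of vector fields of types $W$, $S$, $H$ and $K$, in any number of variables. Our main results are the following.

(1) Every finite tensor product of modules of tensor fields is noetherian. This holds on every smooth affine variety, and remains true over the subalgebras defined by vanishing to a prescribed order at finitely many points.

(2) Every open subalgebra of a formal Lie superalgebra of Cartan type has finite-dimensional cohomology in each degree. For type $W$ this was conjectured by Gelfand and proved by Feigin, Kanel-Belov and Khoroshkin. The new cases include the Gelfand--Fuks cohomology of Hamiltonian and of divergence-free vector fields.

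(3) In the truncated parabolic BGG categories, every simple module has a projective resolution whose terms have finite standard flags.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section*{Introduction}

\subsection{}
The Lie superalgebras of Cartan type $W(m|n)$, $S(m|n)$, $H(m|n)$ and $K(m|n)$ consist of polynomial vector fields in $m$ even and $n$ odd variables. Each has a $\mathbb Z$-grading, and hence a decomposition $\g=\g_-\oplus\g_0\oplus\g_+$. Duan, Shu and Yao \cite{DSY2} studied the parabolic BGG category $\Om$ attached to $\g_-\oplus\g_0$ in the finite-dimensional case $m=0$. They constructed projective covers with standard flags, classified the blocks, and computed the characters of the tilting modules. They also pointed out that parts of this theory persist in infinite dimension; see \cite{DSY1} for Lie algebras of vector fields, and \cite{CSS} for a recent Whittaker analogue.

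When $m=0$ the algebra $U(\g)$ is noetherian, so a finitely generated projective cover is automatically the start of a finitely generated resolution. When $m>0$ it is not noetherian (cf.\ \cite{SW}). The generators of the $i$th syzygy of a simple module $L$ are governed by $H_i(\g_+,L)$, and it is not clear that there are finitely many of them. For the trivial module this is a classical problem.

\subsection{}
Gelfand \cite{Gel} conjectured that the subalgebras of finite codimension in the Lie algebra $W_m$ of formal vector fields have finite-dimensional cohomology in each degree. For $m=1$ this follows from Goncharova's computation \cite{Gon}; see also \cite{FF}. For arbitrary $m$ it was proved by Feigin, Kanel-Belov and Khoroshkin \cite{FKK}.

Their theorem does not cover the other three series, which have infinite codimension in $W_m$. For $S_m$ and $H_m$ there is a difficulty already for the whole algebra, since it does not contain the Euler field and so cohomology can occur in nonzero weights. Gelfand, Kalinin and Fuks \cite{GKF} found such classes for $H_2$. Perchik \cite{Per} computed Euler characteristics, and Guillemin and Shnider \cite{GS} obtained results in a stable range; see also \cite{Fuks}. To our knowledge, the finite-dimensionality of all the spaces $H^i(H_2)$ has remained open. We solve the problem for all four series, including the super case.

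\begin{thm}\label{intro1}
(See Theorem \ref{gelfand}.) Let $\widehat\g$ be the Lie superalgebra of formal vector fields $W(m|n)$, $S(m|n)$, $H(m|n)$ or $K(m|n)$. Let $\mathfrak h\subseteq\widehat\g$ be an open subalgebra, possibly $\widehat\g$ itself, and let $V$ be a finite-dimensional continuous $\mathfrak h$-module. Then
$$\dim H^i_{\mathrm{cont}}(\mathfrak h,V)<\infty\qquad\text{for every }i.$$
\end{thm}

The proof also applies to the odd Hamiltonian and odd contact series and to the five exceptional algebras of \cite{Kac}. For the BGG category we obtain the following.

\begin{thm}\label{intro2}
(See Theorem \ref{resolution}.) Let $\g$ be of Cartan type, and let $M$ be a simple module, or a finite tensor product of simple modules, in a truncated category $\Om_{\geq d}$. Then $M$ has a projective resolution in $\Om_{\geq d}$ in which every term has a finite standard flag. In particular $\sum_L\dim\Ext^i(M,L)<\infty$ for every $i$, where $L$ runs through the simple objects.
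\end{thm}

\subsection{}
Both results come from a noetherian property which needs no grading. Let $X$ be a smooth connected affine variety. We allow $X$ to carry no further structure, a volume form, a symplectic form or a contact form. Let $\s$ be, respectively, the Lie algebra of all, of exact divergence-free, of Hamiltonian, or of contact vector fields on $X$.

\begin{thm}\label{intro3}
(See Theorem \ref{noeth} and Corollary \ref{global}.) Let $\fl\subseteq\s$ consist of the fields which vanish to prescribed orders on a finite, possibly empty, subset of $X$. Then every tensor product $T_1\otimes_\C\cdots\otimes_\C T_q$ of modules of tensor fields on $X$ is a noetherian $\fl$-module, and its homology $H_i(\fl,T_1\otimes\cdots\otimes T_q)$ is finite-dimensional for every $i$.
\end{thm}

For type $W$ on affine space this is the theorem of \cite{FKK}. For the Lie algebra of all vector fields on $X$, finiteness with trivial coefficients was proved by Hennion and Kapranov \cite{HK}. Theorem \ref{intro3} gives it also for the volume-preserving, symplectic and contact fields, and for the Poisson algebra, of any smooth affine variety with such a structure.

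\subsection{}
We outline the proof. The tensor product is the space of sections of a vector bundle on $X^q$. To a submodule $N$ we attach the $D$-module of those differential operators which map into $N$ all functions vanishing to high order on the diagonals and the marked points. On the complement of this locus, $\fl$ moves the $q$ points independently. It follows that our $D$-module is stable under $q$ separate copies of $\s$. After the factors are made irreducible in a suitable sense, it is therefore determined by a right ideal in the group algebra of a permutation group. This determines $N$ up to modules built from $q-1$ factors, and we can use induction on $q$.

The idea of deducing finiteness of homology from a noetherian property of tensor products is taken from \cite{FKK}. Our tensor modules are of the kind studied in \cite{BFN}. The elements of $U(\fl)$ used in Lemma \ref{separate} are relatives of the differentiators of Billig and Futorny \cite{BF}. Replacing a vector bundle by its induced $D$-module is a standard device in the theory of chiral algebras and pseudoalgebras \cite{BD,BDK}. We use no classification of irreducible modules or of invariant operators. Such classifications (for a recent one see \cite{CCK}) concern homology in degree zero.

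\subsection{}
Section \ref{prelim} introduces tensor modules. In Section \ref{bimod} we break them into primitive pieces by means of $D$-modules. Section \ref{submod} describes the submodules of a tensor product of primitive modules. The noetherian property is proved in Section \ref{noethsec}. Section \ref{graded} treats graded Lie superalgebras and the category $\Om$.

\section{Preliminaries}\label{prelim}

The base field is $\C$, and unadorned tensor products are over $\C$. Throughout, $X$ is a smooth connected affine variety of dimension $m\geq1$. We write $A$ for its coordinate ring, $\Theta$ for its vector fields, and $D=\bigcup_rD_r$ for its differential operators, filtered by order. The ideal of a point $x$ is $\fm_x$, and the ideal of the diagonal is $\fd\subset A\otimes A$.

\subsection{Differential operators}
Let $E$ be an $A$-module and $\varphi:A\to E$ a linear map. For $a\in A$ put $\delta_a\varphi=\varphi\circ a-a\circ\varphi$. The map $\varphi$ is a \emph{differential operator} of order $\leq r$ if $\delta_{a_0}\cdots\delta_{a_r}\varphi=0$ for all $a_0,\dots,a_r$. In that case $\varphi(\fa^{k+r})\subseteq\fa^kE$ for every ideal $\fa$.

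\begin{lem}\label{diffop}
\begin{itemize}
\item[(1)] If $E$ is an $A\otimes A$-module killed by a power of $\fd$, then its two $A$-module structures define the same differential operators $A\to E$.
\item[(2)] If $\varphi:A^{\otimes l}\to E$ is a differential operator of order $\leq r$ in each argument, then $\varphi$ vanishes on the $(2r+1)$st power of the ideal of each diagonal $\{x_j=x_{j'}\}\subset X^l$.
\item[(3)] Let $E$ be finitely generated and projective. Every differential operator $A\to E$ has the form $a\mapsto\sum_\nu P_\nu(a)e_\nu$ with $P_\nu\in D$ and $e_\nu\in E$. A linear map $\varphi$ with $\varphi(\fm_x^{r+1})\subseteq\fm_xE$ for all $x\in X$ is a differential operator.
\end{itemize}
\end{lem}

\begin{proof}
(1) The two versions of $\delta_a$ differ by the action of $a\otimes1-1\otimes a$ on $E$. All these operations commute, and long products of the latter vanish.

(2) Let $\delta_a^{(j)}$ be $\delta_a$ taken in the $j$th argument. Precomposition with $a(x_j)-a(x_{j'})$ is $\delta_a^{(j)}-\delta_a^{(j')}$. A product of $2r+1$ such differences kills $\varphi$.

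(3) The first assertion follows by writing $E$ as a summand of a free module. For the second, note that $\delta_{a_i}$ does not change when $a_i$ is replaced by $a_i-a_i(x)$. Hence $\delta_{a_0}\cdots\delta_{a_r}\varphi$ takes values in $\bigcap_x\fm_xE=0$.
\end{proof}

The next fact is standard.

\begin{lem}\label{free}
Let $F$ be a finitely generated module over the coordinate ring of a smooth affine variety, and let $y$ be a point. Suppose that the tangent space at $y$ is spanned by vector fields $\xi$ which admit an operator $\nabla_\xi$ on $F$ with $\nabla_\xi(af)=\xi(a)f+a\nabla_\xi f$. Then $F$ is free near $y$.
\end{lem}

\begin{proof}
Take a minimal generating set of $F_y$. If there is a nonzero relation, choose one whose coefficients have the least possible vanishing order at $y$. This order is positive. Applying a suitable $\nabla_\xi$ gives a relation of smaller order, which is a contradiction.
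\end{proof}

\subsection{Lie algebras of Cartan type on $X$}
We fix one of the following four situations.
\begin{itemize}
\item[(W)] $\s=\Theta$.
\item[(S)] $m\geq2$, $X$ has a volume form $\mu$, and $\s=\{\xi\mid \iota_\xi\mu\text{ is exact}\}$.
\item[(H)] $X$ has a symplectic form, and $\s$ consists of the Hamiltonian fields.
\item[(K)] $m\geq3$, $X$ has a contact form $\alpha$, and $\s$ consists of the fields preserving $\ker\alpha$.
\end{itemize}
In each case we can fix finitely many differential operators $p_s:A\to\Theta$ of order $\leq1$ such that
$$\s=\sum_sp_s(A).$$
In case (W), take $p_s(a)=a\theta_s$ for generators $\theta_s$ of $\Theta$. In case (S), define $p_s$ by $\iota_{p_s(a)}\mu=d(a\beta_s)$ for generators $\beta_s$ of $\Omega^{m-2}(X)$. In cases (H) and (K), take the single operator which sends $a$ to the field with Hamiltonian $a$.

For an ideal $\fa\subseteq A$ of finite codimension, we define
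$$\s_\fa=\text{the Lie subalgebra generated by all }p_s(\fa^2).$$
It is contained in the subalgebra $\s\cap\fa\Theta$, so it preserves every power of $\fa$. For $\fa=A$ it equals $\s$.

Let $\Omega\subset T^*X$ be the complement of the zero section in cases (W), (S), (H), and the complement of the line bundle $\C\alpha$ in case (K).

\begin{lem}\label{trans}
The fields in $\s$ span every tangent space of $X$. Their lifts to $T^*X$ span every tangent space of $\Omega$.
\end{lem}

\begin{proof}
The algebra $A$ is dense in its completion at a point $x$. So the jets at $x$ of elements of $\s$ are those of the formal Lie algebra of the same type, which we may write in standard coordinates. This algebra is transitive. In cases (W), (S), (H), its linear isotropy algebra is $\mathfrak{gl}_m$, $\mathfrak{sl}_m$, $\mathfrak{sp}_m$, and is infinitesimally transitive on nonzero covectors. In case (K) it contains $\mathfrak{sp}(\ker\alpha_x)$ and $\Hom(T_xX/\ker\alpha_x,\ker\alpha_x)$. Hence it is infinitesimally transitive on the covectors which are nonzero on $\ker\alpha_x$.
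\end{proof}

\subsection{Tensor modules}
\begin{defn}
A \emph{tensor module} is a finitely generated $A$-module $T$ with an action of $\s$ such that
\begin{itemize}
\item[(T1)] $\xi(at)=\xi(a)t+a\,\xi t$ for $\xi\in\s$, $a\in A$, $t\in T$;
\item[(T2)] for all $s$ and $t$, the map $a\mapsto p_s(a)t$ is a differential operator $A\to T$.
\end{itemize}
\end{defn}

The usual modules of tensor fields, with the Lie derivative, are examples. By (T1) and finite generation, the order in (T2) is bounded independently of $t$. By Lemmas \ref{free} and \ref{trans}, tensor modules are projective over $A$. The class of tensor modules is closed under $\s$-stable $A$-submodules, the corresponding quotients, and duals $T^\vee=\Hom_A(T,A)$.

\begin{lem}\label{tensor}
Let $T,T'$ be tensor modules, $k\geq1$, and $\fa$ an ideal of finite codimension.
\begin{itemize}
\item[(1)] The space of invariants $T^\s$ is finite-dimensional.
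\item[(2)] $(T\otimes T')/\fd^k(T\otimes T')$ is a tensor module, with $A$ acting on the first factor.
\item[(3)] For large $l$, the algebra $\s_{\fa^l}$ acts trivially on $T/\fa^kT$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $t\in T^\s$. Then $T/At$ is a tensor module, so $At$ is a direct summand of $T$. If $t$ vanishes at a point, then $At$ has rank zero and $t=0$. Thus $T^\s$ embeds in a fibre of $T$.

(2) Finite generation and (T1) are clear. Condition (T2) follows from Lemma \ref{diffop}(1).

(3) By (T2) we have $p_s(\fa^{2l})T\subseteq\fa^kT$ for large $l$.
\end{proof}

\section{Bimodules of differential operators}\label{bimod}

\subsection{Admissible bimodules}
By a \emph{bimodule} we mean a right $D$-module with a commuting left action of $\s$. Equivalently, it is a module over
$$\Lambda=U(\s)\otimes D^{\mathrm{op}}.$$
For a tensor module $T$, the space $\Diff(A,T)=T\otimes_AD$ of differential operators $A\to T$ is a bimodule. Here $D$ acts by precomposition and $\s$ by postcomposition. A bimodule is \emph{admissible} if it is a subquotient of some $\Diff(A,T)$. Since $D$ is noetherian, admissible bimodules are finitely generated over $D$.

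We always regard a bimodule as an $A$-module by right multiplication. The \emph{adjoint action} $\xi*Q=\xi Q-Q\xi$ then satisfies (T1). On $T\otimes_AD$ it is given by
$$\xi*(t\otimes P)=\xi t\otimes P+t\otimes[\xi,P].$$
By Lemma \ref{diffop}(1), each $T\otimes_AD_r$ is a tensor module for the adjoint action. So an admissible bimodule $\cZ$ inherits an exhaustive filtration by tensor modules $\cZ_r$, with $\cZ_rD_1\subseteq\cZ_{r+1}$.

\begin{lem}\label{expand}
Let $\cZ$ be admissible and $Q\in\cZ$. For each $s$ there are finitely many $Q_\nu\in\cZ$ and $P_\nu\in D$ such that
$$p_s(a)\,Q=\sum_\nu Q_\nu\cdot P_\nu(a)\qquad\text{for all }a\in A.$$
In particular, for large $k$ we have $p_s(\fm_x^k)Q\subseteq\cZ\fm_x$ for all $x\in X$.
\end{lem}

\begin{proof}
Let $Q\in\cZ_r$, and write $p_s(a)Q=p_s(a)*Q+Q\,p_s(a)$. As a function of $a$, the first term is a differential operator by (T2). The second is the composite of the differential operator $p_s:A\to D_1$ with the right $A$-linear map $D_1\to\cZ_{r+1}$, $P\mapsto QP$. Now apply Lemma \ref{diffop}(3) to the projective module $\cZ_{r+1}$.
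\end{proof}

\subsection{Composition factors}
The ring $D$ is a noetherian domain. So a finitely generated $D$-module has a rank, which is additive and vanishes exactly for torsion modules. We use the following standard results.
\begin{itemize}
\item[(D1)] The characteristic variety of a finitely generated $D$-module is coisotropic. If it lies in the zero section, the module is finitely generated over $A$ \cite[\S\S2.2--2.3]{HTT}.
\item[(D2)] For a right $D$-module $\cZ$, put $h_i(\cZ)=\Tor_i^D(\cZ,A)$. These spaces are computed by the de Rham complex and vanish for $i>m$. They are finite-dimensional if $\cZ$ is finitely generated over $A$, since $\cZ$ is then holonomic \cite[Theorem 3.2.3]{HTT}.
\end{itemize}

\begin{lem}\label{torsion}
For an admissible bimodule $\cZ$ the following are equivalent:
\begin{itemize}
\item[(a)] $\cZ$ is a torsion $D$-module;
\item[(b)] $\cZ$ is finitely generated over $A$;
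\item[(c)] the left action of $\s$ on $\cZ$ is zero.
\end{itemize}
\end{lem}

\begin{proof}
Fix $r$ with $\cZ=\cZ_rD$.

(a)$\Rightarrow$(b). The good filtration $\cZ_rD_j$ is stable under the adjoint action. On the associated graded module, this action is compatible with the lifts of $\s$ to $T^*X$. By Lemmas \ref{free} and \ref{trans}, that module is locally free on $\Omega$. As $\cZ$ is torsion, its characteristic variety is a proper subset of $T^*X$, and therefore misses $\Omega$.

In cases (W), (S), (H) it thus lies in the zero section. In case (K), note that $\C^\times\alpha$ is a symplectic submanifold of dimension $m+1<2m$. It contains no nonempty coisotropic subvariety, so the same conclusion holds. Now apply (D1).

(b)$\Rightarrow$(c). Fix $x$. By Lemma \ref{expand} there is $k$ such that $p_s(a)\cZ\subseteq\cZ\fm_x$ for all $a\in\fm_x^k$. The image $p_s(a)\cZ$ is a $D$-submodule. By Lemma \ref{free} the quotient is projective over $A$, so the image is a direct summand. Its fibre at $x$ is zero, hence it is zero. The same holds at a second point $y$, after enlarging $k$. Since $A=\fm_x^k+\fm_y^k$, we get (c).

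(c)$\Rightarrow$(b). Here $Q\xi=-\xi*Q$. So $\cZ_r$ is stable under right multiplication by $\s$ and by $A$. These generate $D$, whence $\cZ=\cZ_r$.

Finally (b)$\Rightarrow$(a), because $D$ is not finitely generated over $A$.
\end{proof}

Call an admissible bimodule \emph{primitive} if it is a simple $\Lambda$-module of positive rank over $D$.

\begin{prop}\label{factors}
\begin{itemize}
\item[(1)] An admissible bimodule has a finite filtration whose factors are torsion or primitive.
\item[(2)] A primitive bimodule embeds in $\Diff(A,T)$ for some tensor module $T$.
\end{itemize}
\end{prop}

\begin{proof}
(1) We use induction on the rank. The torsion submodule is a sub-bimodule, so we may assume that $\cZ$ is nonzero and torsion-free. Choose a nonzero sub-bimodule $\cZ'$ of least rank. Any nonzero sub-bimodule of $\cZ'$ has a torsion quotient, so it contains $\s\cZ'$ by Lemma \ref{torsion}. By the same lemma, $\s\cZ'\neq0$. Thus $\s\cZ'$ is primitive, and we pass to $\cZ/\s\cZ'$.

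(2) Let $\cZ=\cZ_rD$ be primitive. Since its rank is positive, $\Hom_D(\cZ,D)\neq0$. So for some $j$ the left $A$-module
$$F=\{\varphi\in\Hom_D(\cZ,D)\mid\varphi(\cZ_r)\subseteq D_j\}$$
is nonzero. Evaluation on generators of $\cZ_r$ embeds $F$ in a finite sum of copies of $D_j$, so $F$ is finitely generated. Define $(\xi\varphi)(Q)=\xi\circ\varphi(Q)-\varphi(\xi Q)$. For $Q\in\cZ_r$ this reads
$$(\xi\varphi)(Q)=[\xi,\varphi(Q)]-\varphi(\xi*Q).$$
Hence $F$ is stable under $\s$ and satisfies (T1). It satisfies (T2) by this formula and Lemma \ref{diffop}(1). The map
$$\cZ\longrightarrow\Diff(A,F^\vee),\qquad Q\longmapsto\bigl(a\mapsto(\varphi\mapsto\varphi(Q)(a))\bigr),$$
is a nonzero homomorphism of bimodules. It is injective because $\cZ$ is simple.
\end{proof}

\subsection{Primitive modules}
For each isomorphism class of primitive bimodules we fix one representative $\cZ\subseteq\Diff(A,T)$. The $\s$-submodule
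$$Z=\{Q(1)\mid Q\in\cZ\}\subseteq T$$
is called a \emph{primitive module}. It contains $Q(a)=(Qa)(1)$ for all $Q\in\cZ$ and $a\in A$. If $\cZ=\cZ_rD$, then
\begin{equation}\label{cover}
\cZ_r\longrightarrow Z,\qquad Q\longmapsto Q(1),
\end{equation}
is surjective. It is a homomorphism of $\s$-modules for the adjoint action on $\cZ_r$.

\begin{prop}\label{devissage}
A tensor module has a finite filtration by $\s$-submodules in which each factor is the trivial module $\C$ or a quotient of a primitive module.
\end{prop}

\begin{proof}
Call an $\s$-module \emph{small} if it is finite-dimensional with trivial composition factors. The left action of $\s$ on a bimodule $\cZ$ induces an action on each $h_i(\cZ)$. If $\cZ$ is admissible and torsion, all $h_i(\cZ)$ are small by Lemma \ref{torsion} and (D2).

Let $\cZ\subseteq\Diff(A,T)$ be primitive, with cokernel $\mathcal C$. The $D$-module $\Diff(A,T)$ is projective, and its $h_0$ is $T$, by evaluation at $1$. Therefore $h_i(\cZ)\cong h_{i+1}(\mathcal C)$ for $i\geq1$, and there is an exact sequence
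\begin{equation}\label{h0}
0\longrightarrow h_1(\mathcal C)\longrightarrow h_0(\cZ)\longrightarrow Z\longrightarrow0.
\end{equation}
Descending induction on $i$, together with Proposition \ref{factors}(1), now shows that $h_i$ of every admissible bimodule is small for $i\geq1$. In particular, the kernel in \eqref{h0} is small.

Finally let $T'$ be any tensor module, and filter $\Diff(A,T')$ as in Proposition \ref{factors}(1). The functor $h_0$ is right exact. So $T'$ acquires a finite filtration whose factors are quotients of modules $h_0(\cZ)$, with $\cZ$ torsion or primitive. By \eqref{h0} this can be refined to the required filtration.
\end{proof}

\section{Submodules of tensor products of primitive modules}\label{submod}

\subsection{Notation}\label{notation}
Fix $q\geq1$ and an ideal $\fa\subseteq A$ of finite codimension. Put $\fl=\s_\fa$ and $B=A^{\otimes q}$. Let $\fd_{ij}\subset B$ be the ideal of the diagonal $\{x_i=x_j\}$, and let $\fa_i\subseteq B$ be generated by $\fa$ in the $i$th factor. Put
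$$I=\prod_{i<j}\fd_{ij}\cdot\prod_i\fa_i,\qquad Y=X^q\setminus V(I).$$
The diagonal action of $\fl$ on $B$ preserves all these ideals. A point $z=(z_1,\dots,z_q)\in Y$ has distinct coordinates, none of them in $V(\fa)$. By the Chinese remainder theorem,
\begin{equation}\label{crt}
\fa^2\longrightarrow\prod_{i=1}^qA/\fm_{z_i}^k\quad\text{is surjective for all }z\in Y,\ k\geq1.
\end{equation}
In particular, the diagonal fields coming from $\fl$ span every tangent space of $Y$.

Let $\cZ^1,\dots,\cZ^q$ be primitive bimodules from our list of representatives, so that isomorphic ones are equal. Let $Z^1,\dots,Z^q$ be the corresponding primitive modules. Put
$$M=Z^1\otimes\cdots\otimes Z^q,\qquad\cM=\cZ^1\otimes\cdots\otimes\cZ^q\subseteq\Hom_\C(B,M).$$

A permutation $\sigma\in\mathfrak S_q$ acts on $B$ by moving the $j$th factor to position $\sigma(j)$. Let $\cM\sigma=\{Q\circ\sigma\mid Q\in\cM\}$, and form the external direct sum
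$$\tM=\bigoplus_{\sigma\in\mathfrak S_q}\cM\sigma.$$
An element $R=(R_\sigma)$ is evaluated on $b\in B$ by $R(b)=\sum_\sigma R_\sigma(b)$.

The algebra $D^{\otimes q}$ acts on each summand by precomposition. For $\xi\in\s$, let $\xi^{(j)}$ act on $\cM\sigma$ by postcomposition with $\xi$ in position $\sigma(j)$. This makes $\tM$ a $\Lambda^{\otimes q}$-module, with
$$\cM\sigma\cong\cZ^{\sigma(1)}\boxtimes\cdots\boxtimes\cZ^{\sigma(q)}.$$
Postcomposition with the diagonal action of $\xi$ on $M$ is $\sum_j\xi^{(j)}$.

The algebra $\Lambda$ has countable dimension, so its simple modules have only scalar endomorphisms. By the density theorem, each $\cM\sigma$ is a simple $\Lambda^{\otimes q}$-module with only scalar endomorphisms. It is isomorphic to $\cM$ exactly when $\sigma$ lies in
$$\Gamma=\{\sigma\in\mathfrak S_q\mid\cZ^{\sigma(j)}=\cZ^j\text{ for all }j\}.$$
The group $\Gamma$ permutes the factors of $M$, commuting with the diagonal action of $\s$. For $\sigma\in\Gamma$, the map $Q\mapsto\sigma\circ Q$ is an isomorphism $\cM\to\cM\sigma$ of $\Lambda^{\otimes q}$-modules. So $\tM$ is semisimple, and its isotypic component of type $\cM$ is
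\begin{equation}\label{isotypic}
\bigoplus_{\sigma\in\Gamma}\cM\sigma=\C\Gamma\otimes\cM,
\end{equation}
where $w\otimes Q$ corresponds to $w\circ Q$.

\subsection{The $D$-module of a submodule}
For an $\fl$-submodule $N\subseteq M$, define
$$\cN=\{R\in\tM\mid R(I^k)\subseteq N\text{ for some }k\}.$$
The following lemma is the key step. It recovers $q$ separate actions of $\s$ from the single diagonal action of $\fl$.

\begin{lem}\label{key}
The space $\cN$ is a $\Lambda^{\otimes q}$-submodule of $\tM$.
\end{lem}

\begin{proof}
A differential operator of order $r$ maps $I^{k+r}$ into $I^k$, so $\cN$ is a right $D^{\otimes q}$-submodule. It is also stable under postcomposition with $\fl$. Hence it is stable under the diagonal adjoint action of $\fl$. Since $I$ is finitely generated, no nonzero element of $\mathcal E=\tM/\cN$ is killed by a power of $I$.

(i) We claim that
\begin{equation}\label{fibres}
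\bigcap_{z\in Y}\mathcal E\,\fm_z=0.
\end{equation}
Let $\mathcal E_r$ be the image in $\mathcal E$ of $\bigoplus_\sigma(\cZ^1_r\otimes\cdots\otimes\cZ^q_r)\sigma$. This is a finitely generated $B$-module, stable under the adjoint action of $\fl$. By Lemma \ref{free}, the modules $\mathcal E_r$ and $\mathcal E_{r'}/\mathcal E_r$, for $r'\geq r$, are locally free on $Y$. It follows that $\mathcal E_r\cap\mathcal E\fm_z=\mathcal E_r\fm_z$ for $z\in Y$.

So an element of $\mathcal E_r$ which lies in the intersection \eqref{fibres} gives a section of a vector bundle on $Y$ vanishing at every point. That section is zero. Hence the element is killed by a power of $I$, and is itself zero.

(ii) Let $R\in\cN$ and $\xi=p_s(a)$. Fix $j$ and $z\in Y$. By Lemma \ref{expand} there is $k$ such that, for each $i$,
$$p_s(c)^{(i)}R\in\tM\fm_z\qquad\text{whenever }c\in\fm_{z_i}^k.$$
Using \eqref{crt}, choose $a'\in\fa^2$ with $a-a'\in\fm_{z_j}^k$ and $a'\in\fm_{z_i}^k$ for $i\neq j$. Then $\eta=p_s(a')$ lies in $\fl$, and
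$$\xi^{(j)}R-\eta\circ R=p_s(a-a')^{(j)}R-\sum_{i\neq j}p_s(a')^{(i)}R\in\tM\fm_z.$$
Since $\eta\circ R\in\cN$, the image of $\xi^{(j)}R$ in $\mathcal E$ lies in $\mathcal E\fm_z$. This holds for every $z\in Y$, so $\xi^{(j)}R\in\cN$ by \eqref{fibres}.
\end{proof}

Next we show that every vector of $N$ produces elements of $\cN$. For $v\in M$, $\sigma\in\mathfrak S_q$ and a tuple of indices $\mathbf s=(s_1,\dots,s_q)$, define a linear map $R^{v,\mathbf s}_\sigma:B\to M$ as follows. Its value on $a_1\otimes\cdots\otimes a_q$ is obtained from $v$ by applying $p_{s_j}(a_j)$ in position $\sigma(j)$, for every $j$.

\begin{lem}\label{separate}
We have $R^{v,\mathbf s}_\sigma\in\cM\sigma$. If $v\in N$, then $(R^{v,\mathbf s}_\sigma)_{\sigma\in\mathfrak S_q}\in\cN$.
\end{lem}

\begin{proof}
Let $Q\in\cZ^i$. Evaluating the identity of Lemma \ref{expand} at $1$ shows that $a\mapsto p_s(a)Q(1)$ is the operator $\sum_\nu Q_\nu\circ P_\nu$, which lies in $\cZ^i$. Taking tensor products gives the first assertion.

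Now define a linear map $u:B\to U(\s)$ by
$$u(a_1\otimes\cdots\otimes a_q)=p_{s_1}(a_1)\cdots p_{s_q}(a_q).$$
Since $I^2\subseteq(\fa^2)^{\otimes q}$, we have $u(I^2)\subseteq U(\fl)$. Thus $u(b)v\in N$ for $b\in I^2$.

By the Leibniz rule, $u(b)v$ is a sum over all maps $f:\{1,\dots,q\}\to\{1,\dots,q\}$. In the term indexed by $f$, the field $p_{s_j}(a_j)$ acts in position $f(j)$. The bijections contribute $\sum_\sigma R^{v,\mathbf s}_\sigma(b)$.

Suppose that $f(j)=f(j')=i$ with $j\neq j'$. Let $T$ be the tensor module containing $Z^i$. For $t\in T$, the expression $\prod_{f(l)=i}p_{s_l}(a_l)\,t$ is a differential operator of bounded order in each $a_l$, by (T1) and (T2). By Lemma \ref{diffop}(2), the term indexed by $f$ vanishes when $b$ lies in a high power of $\fd_{jj'}$. Therefore
$$\sum_\sigma R^{v,\mathbf s}_\sigma(b)=u(b)v\in N\qquad\text{for }b\in I^k,\ k\gg0.\qedhere$$
\end{proof}

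\subsection{Upper and lower bounds for a submodule}
Choose $r$ with $\cZ^i=\cZ^i_rD$ for all $i$, and put $G=\cZ^1_r\otimes\cdots\otimes\cZ^q_r\subseteq\cM$. This is a tensor product of $q$ tensor modules. By \eqref{cover}, the map $\pi:G\to M$, $Q\mapsto Q(1)$, is a surjection of $\s$-modules. Put also
$$M_0=\sum_{i=1}^qZ^1\otimes\cdots\otimes(Z^i)^\s\otimes\cdots\otimes Z^q.$$
This is the kernel of the tensor product of the action maps $Z^i\to\Hom_\C(\s,Z^i)$. In other words, it is the common kernel of the operators $\xi_1\otimes\cdots\otimes\xi_q$ with $\xi_i\in\s$.

To an $\fl$-submodule $N\subseteq M$ we attach
$$J(N)=\{w\in\C\Gamma\mid w\otimes\cM\subseteq\cN\}.$$
Clearly $N\subseteq N'$ implies $J(N)\subseteq J(N')$.

\begin{prop}\label{sandwich}
The space $J(N)$ is a right ideal of $\C\Gamma$. If $J(N)=e\,\C\Gamma$ with $e$ idempotent, then for some $k$
$$e\,\pi(GI^k)\subseteq N\subseteq eM+M_0.$$
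\end{prop}

\begin{proof}
The ideal $I$ is symmetric, so $\cN$ is stable under precomposition with permutations. For $\sigma\in\Gamma$ and $Q\in\cM$ we have $w\sigma Q=w(\sigma Q\sigma^{-1})\sigma$ and $\sigma Q\sigma^{-1}\in\cM$. Thus $J(N)$ is a right ideal.

As $e\otimes G\subseteq\cN$ and $G$ is finitely generated over $B$, there is one $k$ with $eQ(I^k)\subseteq N$ for all $Q\in G$. This is the first inclusion.

By Lemma \ref{key}, $\cN$ is the direct sum of its intersections with the isotypic components of $\tM$. Its intersection with \eqref{isotypic} is $J(N)\otimes\cM$. So for $v\in N$, Lemma \ref{separate} gives
$$(R^{v,\mathbf s}_\sigma)_{\sigma\in\Gamma}\in e\,\C\Gamma\otimes\cM.$$
This element is therefore killed by left multiplication by $1-e$. For $\tau\in\Gamma$ we have $\tau\circ R^{v,\mathbf s}_\sigma=R^{\tau v,\mathbf s}_{\tau\sigma}$. Taking the component indexed by the identity permutation, we obtain
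$$R_{\mathrm{id}}^{(1-e)v,\,\mathbf s}=0\qquad\text{for all }\mathbf s.$$
Since $\s=\sum_sp_s(A)$, the vector $(1-e)v$ is killed by all $\xi_1\otimes\cdots\otimes\xi_q$. Hence $(1-e)v\in M_0$.
\end{proof}

\section{The noetherian property and finiteness of homology}\label{noethsec}

\subsection{The main theorem}
\begin{thm}\label{noeth}
Let $T_1,\dots,T_q$ be tensor modules, and let $\fa\subseteq A$ be an ideal of finite codimension. Then $T_1\otimes\cdots\otimes T_q$ is a noetherian $\s_\fa$-module.
\end{thm}

\begin{proof}
We use induction on $q$, for all $\fa$ at once. The case $q=0$ is trivial. Let $q\geq1$.

(i) By Proposition \ref{devissage}, the module has a finite filtration whose factors are quotients of tensor products of at most $q$ primitive modules. A product of fewer than $q$ primitive modules embeds in a product of fewer than $q$ tensor modules, so it is noetherian. It remains to treat $M=Z^1\otimes\cdots\otimes Z^q$. We use the notation of Section \ref{submod}.

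(ii) The module $M_0$ is noetherian. Indeed, each $(Z^i)^\s$ is a finite-dimensional trivial module by Lemma \ref{tensor}(1), so the induction hypothesis applies.

(iii) We show that $G/GI^k$ is noetherian for every $k$. Let $\fp$ be one of the ideals $\fd_{ij}$, $\fa_i$, and let $l\geq1$.

If $\fp=\fd_{ij}$, then $G/G\fp^l$ is a tensor product of $q-1$ tensor modules, by Lemma \ref{tensor}(2). If $\fp=\fa_i$, restrict to a subalgebra $\s_{\fa^{l'}}\subseteq\s_\fa$ with $l'$ large. By Lemma \ref{tensor}(3), $G/G\fp^l$ then becomes a finite direct sum of tensor products of $q-1$ tensor modules. In both cases $G/G\fp^l$ is noetherian over $\s_\fa$.

By the Artin--Rees lemma, $\bigcap_\fp\fp^l\subseteq I^k$ for large $l$. Since $G$ is projective over $B$, we get $\bigcap_\fp G\fp^l\subseteq GI^k$. So $G/GI^k$ is a subquotient of $\bigoplus_\fp G/G\fp^l$, and is noetherian.

(iv) Let $N_1\subseteq N_2\subseteq\cdots$ be $\s_\fa$-submodules of $M$. The right ideals $J(N_j)$ stabilize. After discarding finitely many terms, they all equal $e\,\C\Gamma$ for one idempotent $e$. By Proposition \ref{sandwich} there is $k$ with
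$$e\,\pi(GI^k)\subseteq N_1\subseteq N_2\subseteq\cdots\subseteq eM+M_0.$$
The module $(eM+M_0)/e\pi(GI^k)$ is a quotient of $(G/GI^k)\oplus M_0$. It is noetherian by (ii) and (iii), so the chain stabilizes.
\end{proof}

\subsection{Homology}
Say that an $\s_\fa$-module is of \emph{tensor type} if it is a subquotient of a finite direct sum of finite tensor products of tensor modules. The empty product $\C$ is allowed. This class is closed under subquotients and tensor products, and its members are noetherian by Theorem \ref{noeth}.

\begin{thm}\label{homology}
Let $\g$ be a Lie superalgebra whose even part contains $\s_\fa$, and let $M$ be a $\g$-module. Suppose that $\g$ and $M$ are of tensor type over $\s_\fa$. Then $\dim H_i(\g,M)<\infty$ for every $i$.
\end{thm}

\begin{proof}
The chain space $\bigwedge^i\g\otimes M$ is a quotient of $\g^{\otimes i}\otimes M$, so it is a noetherian $\s_\fa$-module. Hence so is its subquotient $H_i(\g,M)$. But $\g$ acts trivially on its homology, and a noetherian module with trivial action is finite-dimensional.
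\end{proof}

\begin{coro}\label{global}
Let $\fl$ be a Lie algebra with $\s\cap\fa\Theta\subseteq\fl\subseteq\Theta$, and let $M$ be a finite tensor product of modules of tensor fields. Then $M$ is noetherian over $\fl$, and all $H_i(\fl,M)$ are finite-dimensional. In particular, the Lie algebras of all volume-preserving, symplectic or contact vector fields on $X$ have finite-dimensional homology in each degree. For symplectic $X$, so does the Poisson algebra $A$.
\end{coro}

\begin{proof}
The algebra $\fl$ contains $\s_\fa$ and is an $\s_\fa$-submodule of the tensor module $\Theta$. So Theorems \ref{noeth} and \ref{homology} apply. The Poisson algebra acts on its own chain spaces $\bigwedge^iA$ through its quotient $\s$, and the proof of Theorem \ref{homology} applies unchanged.
\end{proof}

\section{Graded Lie superalgebras and the category $\Om$}\label{graded}

\subsection{Graded modules}
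Now let $X=\C^m$ with its standard structure, so that $\s$ is the polynomial Lie algebra $W_m$, $S_m$, $H_m$ or $K_m$. Give $\s$ and $A$ a positive multiple of the standard grading. The negative part $\s_-$ consists of the translations, or in the contact case is a Heisenberg algebra. It integrates to a unipotent group acting simply transitively on $X$.

\begin{lem}\label{embed}
Let $M$ be a graded $\s$-module which is bounded below and has finite-dimensional homogeneous components. If $\dim M^{\s_-}<\infty$, then $M$ embeds in a tensor module.
\end{lem}

\begin{proof}
Choose $j$ with $M^{\s_-}\subseteq M_{\leq j}$. Then $V=M/M_{>j}$ is a finite-dimensional $\s_{\geq0}$-module. Let $T$ be the graded coinduced module $\Hom_{U(\s_{\geq0})}(U(\s),V)$. The kernel of the natural map $M\to T$ is a graded submodule contained in $M_{>j}$. If it were nonzero, its lowest component would be killed by $\s_-$. So $M\to T$ is injective.

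The module coinduced from $\C$ is the algebra $A$. Thus $T$ is a free $A$-module of rank $\dim V$, and it satisfies (T1).

It remains to check (T2). The module $T$ is bounded below, and $\fm_0T$ contains all its components of high degree. So for some $k$ we have
$$(\s\cap\fm_x^k\Theta)\,T\subseteq\fm_xT$$
at $x=0$. The algebra $\s_-$ acts locally nilpotently on $A$, $\s$ and $T$. Hence the unipotent group acts compatibly on all three, and the inclusion holds at every $x$. It follows that $p_s(\fm_x^{k+1})t\subseteq\fm_xT$ for all $x$ and $t$. Now (T2) follows from Lemma \ref{diffop}(3).
\end{proof}

\subsection{Gelfand's problem}
Let $\g=\bigoplus_{i\geq-c}\g_i$ be a graded Lie superalgebra with finite-dimensional components. We consider the following condition.
\begin{itemize}
\item[(C)] No nonzero ideal of $\g$ is contained in $\g_{\geq0}$, and $\g_{\bar0}$ has a graded subalgebra $\s$ as above with $\s_-=(\g_-)_{\bar0}$.
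\end{itemize}

Condition (C) holds for the infinite-dimensional algebras $W(m|n)$, $S(m|n)$, $H(m|n)$, $K(m|n)$ with their principal gradings, whether or not the grading element is adjoined. One takes $\s=W_m,S_m,H_m,K_m$, defined using only the even variables, where $K_1=W_1$. For $S(1|n)$ one takes instead the copy of $W_1$ given by the fields $f\partial_x+\frac1nf'\sum_j\theta_j\partial_{\theta_j}$.

By the descriptions in \cite{Kac,CK}, condition (C) also holds for the series $HO$ and $KO$ with $\s=W_m$, and for $SHO$ and $SKO$ with $\s=S_m$. It holds for $E(1,6)$, $E(3,6)$, $E(3,8)$, $E(4,4)$, $E(5,10)$ with $\s=W_1,W_3,W_3,W_4,S_5$ respectively.

For a finite-dimensional graded $\g_{\geq0}$-module $E$, let $\nabla(E)$ be the graded coinduced module $\Hom_{U(\g_{\geq0})}(U(\g),E)$.

\begin{lem}\label{type}
Assume \textup{(C)}. Then $\g$ and all $\nabla(E)$ embed, as $\s$-modules, in tensor modules.
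\end{lem}

\begin{proof}
Over $\g_-$ we have $\nabla(E)\cong U(\g_-)^*\otimes E$, where the star denotes the graded dual. Since $\s_-=(\g_-)_{\bar0}$, the $\s_-$-invariants have dimension $2^{\dim(\g_-)_{\bar1}}\dim E$. So Lemma \ref{embed} applies to $\nabla(E)$. The kernel of the natural map $\g\to\nabla(\g/\g_{\geq0})$ is an ideal contained in $\g_{\geq0}$, hence is zero.
\end{proof}

Every $\g_{\geq k}$ contains $\s_\fa$, where $\fa$ is a high power of $\fm_0$. Theorem \ref{homology} and Lemma \ref{type} therefore give the following.

\begin{coro}\label{tail}
Assume \textup{(C)}, and let $k\geq0$. Let $M$ be a subquotient of $\nabla(E_1)\otimes\cdots\otimes\nabla(E_q)$, where $q\geq0$. Then $M$ is noetherian over $\g_{\geq k}$, and $\dim H_i(\g_{\geq k},M)<\infty$ for every $i$.
\end{coro}

\begin{thm}\label{gelfand}
Assume \textup{(C)}, and let $\widehat\g=\prod_i\g_i$. Let $\mathfrak h\subseteq\widehat\g$ be an open subalgebra, and $V$ a finite-dimensional continuous $\mathfrak h$-module. Then $\dim H^i_{\mathrm{cont}}(\mathfrak h,V)<\infty$ for every $i$.
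\end{thm}

\begin{proof}
(i) The continuous cochain complex of $\widehat\g_{\geq k}$ with trivial coefficients is the graded dual of the chain complex of $\g_{\geq k}$. By Corollary \ref{tail}, its cohomology is finite-dimensional in each degree.

(ii) Let $V'$ be a finite-dimensional continuous $\widehat\g_{\geq k}$-module. Some ideal $\widehat\g_{\geq k'}$ acts trivially on it. The Hochschild--Serre spectral sequence of this ideal has
$$E_2^{a,b}=H^a\bigl(\widehat\g_{\geq k}/\widehat\g_{\geq k'},\ H^b_{\mathrm{cont}}(\widehat\g_{\geq k'})\otimes V'\bigr).$$
These spaces are finite-dimensional by (i). Hence so are all $H^i_{\mathrm{cont}}(\widehat\g_{\geq k},V')$.

(iii) Choose $k\geq0$ with $\mathfrak n=\widehat\g_{\geq k}\subseteq\mathfrak h$. The Hochschild--Serre spectral sequence of the subalgebra $\mathfrak n$ has
$$E_1^{a,b}=H^b_{\mathrm{cont}}\bigl(\mathfrak n,\ \textstyle\bigwedge^a(\mathfrak h/\mathfrak n)^*\otimes V\bigr).$$
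These spaces are finite-dimensional by (ii), and the theorem follows.
\end{proof}

This proves Theorem \ref{intro1} for the infinite-dimensional algebras. For the finite-dimensional ones there is nothing to prove, as each cochain space is finite-dimensional.

\subsection{Projective resolutions in $\Om$}
Assume (C). Assume also that $\mathfrak k=(\g_0)_{\bar0}$ is reductive and acts semisimply on $\g$, as it does for the four Cartan series. Following \cite{DSY2}, let $\Om$ be the category of graded $\g$-modules with finite-dimensional components which are semisimple over $\mathfrak k$ and locally finite over $\g_{\leq0}$. Morphisms are even and preserve degrees. The truncated category $\Om_{\geq d}$ consists of the objects which vanish in degrees less than $d$.

Let $E$ be a finite-dimensional simple $\g_0$-module placed in one degree. The standard module is $\Delta(E)=U(\g)\otimes_{U(\g_{\leq0})}E$, and $\nabla(E)$ is the costandard module. The simple objects of $\Om$ are the heads $L(E)$ of the modules $\Delta(E)$. The lowest component of $L(E)$ is $E$, so $L(E)$ embeds in $\nabla(E)$.

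Let $V$ be a finite-dimensional semisimple $\mathfrak k$-module placed in a degree $j\geq d$. Let $V^{\geq d}$ be the quotient of $U(\g_{\leq0})\otimes_{U(\mathfrak k)}V$ by its components of degree less than $d$. This quotient is finite-dimensional. Put
$$P(V)=U(\g)\otimes_{U(\g_{\leq0})}V^{\geq d}.$$
For $M\in\Om_{\geq d}$ we have $\Hom(P(V),M)=\Hom_{\mathfrak k}(V,M_j)$, so $P(V)$ is projective in $\Om_{\geq d}$. A composition series of $V^{\geq d}$ induces a finite standard flag of $P(V)$. Moreover, $P(V)$ is free of finite rank over $U(\g_+)$.

\begin{thm}\label{resolution}
Let $M\in\Om_{\geq d}$ be a subquotient of a finite tensor product of costandard modules; for example, a finite tensor product of simple modules. Then the following statements hold.
\begin{itemize}
\item[(1)] $M$ has a projective resolution in $\Om_{\geq d}$ whose terms have finite standard flags.
\item[(2)] For every $i$ we have $\sum_L\dim\Ext^i_{\Om_{\geq d}}(M,L)<\infty$, where $L$ runs through the simple objects of $\Om_{\geq d}$.
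\end{itemize}
\end{thm}

\begin{proof}
(1) Consider the objects $N\in\Om_{\geq d}$ such that all $H_i(\g_+,N)$ are finite-dimensional. By Corollary \ref{tail}, $M$ is one of them.

Let $N$ be such an object. It is bounded below and $N/\g_+N$ is finite-dimensional, so $N$ is generated by finitely many of its components $N_j$. Hence there is an exact sequence
$$0\longrightarrow N'\longrightarrow P\longrightarrow N\longrightarrow0,$$
where $P$ is a finite direct sum of modules $P(N_j)$. Since $P$ is free of finite rank over $U(\g_+)$, the long exact homology sequence shows that all $H_i(\g_+,N')$ are finite-dimensional. Repeating the construction gives the resolution.

(2) The space $\Hom(\Delta(E),L)$ is finite-dimensional, and it is nonzero only when $L$ is the head of $\Delta(E)$. So $\sum_L\dim\Hom(P,L)<\infty$ whenever $P$ has a finite standard flag. Now apply (1).
\end{proof}

For $m=0$ the same proof applies, because then $\g$ and all $\nabla(E)$ are finite-dimensional. This completes the proof of Theorem \ref{intro2}.

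\begin{rem}
(1) Let $M=\nabla(E_1)\otimes\cdots\otimes\nabla(E_q)$. For simple $E$ we have $\Hom(M,\nabla(E))=\Hom_{\g_0}(H_0(\g_+,M),E)$. So Corollary \ref{tail} shows that, for fixed arguments, there are only finitely many linearly independent invariant $q$-linear operators, all irreducible targets being counted together.

(2) Our argument is not effective. It does not compute the spaces $H^i_{\mathrm{cont}}(\mathfrak h,V)$, and it gives no explicit bound for the weights in which they occur.
\end{rem}

\end{document}
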